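\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\cN{\mathcal N}
\newcommand\cM{\mathcal M}
\newcommand\cG{\mathcal G}
\newcommand\cE{\mathcal E}
\newcommand\cW{\mathcal W}
\newcommand\cK{\mathcal K}
\newcommand\cL{\mathcal L}
\newcommand\cD{\mathcal D}
\newcommand\cO{\mathcal O}
\newcommand\bH{\mathbb H}
\newcommand\bS{\mathbb S}
\newcommand\bI{\mathbb I}
\newcommand\bQ{\mathbb Q}
\newcommand\sA{\mathsf A}
\newcommand\sC{\mathsf C}
\newcommand\sH{\mathsf H}
\newcommand\sI{\mathsf I}
\newcommand\sL{\mathsf L}
\newcommand\sV{\mathsf V}
\newcommand\hK{\widehat K}
\newcommand\dd{\,{\rm d}}
\newcommand\no[1]{\,{:}#1{:}\,}
\newcommand\jp[1]{\langle #1\rangle}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}
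\allowdisplaybreaks

\title[Lenard--Balescu correction and Coulomb logarithm]{Derivation of the Lenard--Balescu correction and the Coulomb logarithm for Fermi gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive the collisional correction to mean-field theory for a homogeneous 3D Fermi gas with the exact Coulomb interaction. For linearly stable data and times up to a small power of the particle number, the correction is given by the quantum Lenard--Balescu operator with exchange. Its leading part is Landau's operator multiplied by the Coulomb logarithm. No cut-off is imposed on the interaction. The proof combines Bogoliubov's approximation for particle-hole pairs with a truncation in the number of excitations.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Landau's kinetic equation \cite{Landau} for a homogeneous plasma of $N$ particles is $\partial_tf=N^{-1}\ell\,Q_{\rm L}(f)$, where
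\begin{equation}\label{eq:Landau}
Q_{\rm L}(f)(v)=\pi^2g^2\,\nabla_v\cdot\int_{\R^3}\frac{\Pi(v-v')}{|v-v'|}\Big(F(v')\nabla f(v)-F(v)\nabla f(v')\Big)\dd v'.
\end{equation}
Here $g$ is the coupling constant, $\Pi(z)$ is the projection onto $z^\perp$, and $F=f(1-\lambda f)$. The classical operator has $\lambda=0$, while $\lambda>0$ accounts for the Pauli principle. The factor $\ell$ is the Coulomb logarithm. It stands for an integral over wave numbers which diverges at both ends and is cut off by hand. Lenard \cite{Lenard} and Balescu \cite{Bal60} found by formal arguments that collective screening cures the divergence at long distances. In the quantum version of their theory \cite{Bal61,WP}, the de Broglie wavelength cures the one at short distances. Our aim is to obtain these collision operators, together with the value of $\ell$, from the Schr\"odinger equation.

The microscopic system is a gas of spinless fermions on the torus $(\R/2\pi\Z)^3$. In terms of the annihilation operators $a_p$ of the plane waves $e^{ip\cdot x}$, $p\in\Z^3$, its Hamiltonian is
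\begin{equation}\label{eq:HN}
H_N=\sum_p\frac{\hbar^2|p|^2}{2}a_p^*a_p+W,\qquad
W=\frac1{2N}\sum_{k,p,q}\hK(k)\,a^*_{p+k}a^*_qa_{q+k}a_p ,
\end{equation}
with $\hK(k)=g|k|^{-2}$ for $k\ne0$, $\hK(0)=0$, and $g\in\R$ fixed. Thus the pair potential is $N^{-1}K$, where $K$ is the periodic Coulomb potential, $K(x)\sim2\pi^2g/|x|$ near the origin. The operator $H_N$ is self-adjoint on each particle sector of Fock space, and a density matrix evolves by
$$\Gamma(t)=e^{-itH_N/\hbar}\,\Gamma(0)\,e^{itH_N/\hbar}.$$
We take for $\Gamma(0)$ the quasi-free state in which the modes are occupied independently, with probabilities
\begin{equation}\label{eq:np}
n_p=\lambda f(\hbar p),\qquad \lambda=N\hbar^3,\qquad \int_{\R^3}f=1 .
\end{equation}
The mean particle number is then asymptotic to $N$. Such a state is stationary in Hartree--Fock theory, so any change of the occupation numbers $n_p(t)={\rm Tr}\,(\Gamma(t)a_p^*a_p)$ is caused by correlations.

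We will compute this change for $N^{-1/2}\ll\hbar\lesssim N^{-1/3}$ and $0\le t\le N^\delta$. Tested against a smooth function of the velocity, it equals $t$ times the quantum Lenard--Balescu operator, up to an error which is bounded uniformly in $N$ and $t$. To leading order this gives \eqref{eq:Landau} with $\ell=\log(1/\hbar)$. To our knowledge, this is the first derivation of either collision operator from a many-body dynamics with the Coulomb singularity. We do not reach the kinetic time $N/\log N$, at which $f$ would change by order one, and we do not treat classical particles.

The closest earlier result is due to Duerinckx and Saint-Raymond \cite{DSR}, whose formulation of the problem we follow. For classical particles on a torus with a smooth potential, they obtained the Lenard--Balescu operator as the first correction to mean-field theory on times $N^r$, with $r>0$ small; see also \cite{Due}. For regular potentials, the Landau operator has been obtained in a consistency result \cite{BPS} and from a truncated model \cite{VW}, and quantum collision terms have been identified in \cite{BCEP,CC}. The Coulomb logarithm was justified in \cite{AV}, but starting from a Boltzmann equation with a screened cross-section. For many-body Coulomb systems even the leading order is delicate. We refer to \cite{PRSS,CLS} for fermions, and to \cite{DJ,NN} for recent progress on classical particles.

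Our starting point is the way Nam and Salzmann \cite{NS} treat the cubic term in the dynamics of Bose gases with three-body forces. They work on a truncated Fock space, where this term is a perturbation, and then show that the truncation is rarely felt. We combine their idea with the doubling of Fock space used for mixed states in \cite{AW,BJPSS,CLS}, and with the treatment of particle-hole pairs as approximate bosons \cite{BNPSS,CHN}.

\section{Main results}

\subsection{The Lenard--Balescu correction}
We write $\widehat h(y)=\int h(v)e^{-iy\cdot v}\dd v$. We assume that $f=f_0^2$ with a real Schwartz function $f_0$, and that $f$ satisfies the Penrose stability condition
\begin{equation}\label{eq:Penrose}
1+g\int_0^\infty e^{izt}\,t\,\widehat f(tk)\dd t\ne0\qquad\text{for all }k\in\Z^3\setminus\{0\},\ \Im z\ge0 .
\end{equation}
This holds for any $f$ if $|g|$ is small, and for any $g>0$ if $f$ is radial and positive (see \cite{MV}). The parameters are subject to
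\begin{equation}\label{eq:scaling}
\hbar\ge N^{-1/2+\theta},\qquad \lambda\|f\|_\infty\le1-\theta,
\end{equation}
for a fixed $0<\theta\le1/12$. In particular, the usual fermionic scaling $\hbar\sim N^{-1/3}$ is allowed.

Let $\phi$ be a real Schwartz function on $\R^3$. For $k\in\Z^3\setminus\{0\}$ put
\begin{align*}
D_kh(w)&=\hbar^{-1}\big(h(w+\hbar k/2)-h(w-\hbar k/2)\big),\\
S_k(w)&=f(w+\hbar k/2)\big(1-\lambda f(w-\hbar k/2)\big),\\
\Xi_k(w,w')&=\big(D_k\phi(w)-D_k\phi(w')\big)\big(S_k(w')D_kf(w)-S_k(w)D_kf(w')\big),
\end{align*}
and introduce the Lindhard dielectric function
$$\epsilon_\hbar(k,\omega)=1+\frac{2g}{\hbar|k|^2}\int_0^\infty e^{i\omega t}\sin\Big(\frac{\hbar|k|^2t}2\Big)\widehat f(tk)\dd t .$$
In weak form, the quantum Lenard--Balescu operator with exchange is
\begin{equation}\label{eq:QN}
Q_N[\phi]=\sum_{k\ne0}\big(q_k^{\rm dir}+q_k^{\rm ex}\big),
\end{equation}
where
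\begin{align*}
q_k^{\rm dir}&=-\frac\pi2\iint\frac{\hK(k)^2}{|\epsilon_\hbar(k,k\cdot w)|^2}\,\Xi_k(w,w')\,\delta_0\big(k\cdot(w-w')\big)\dd w\dd w',\\
q_k^{\rm ex}&=\frac\pi2\iint\hK(k)\,\frac{g\hbar^2}{|w-w'|^2}\,\Xi_k(w,w')\,\delta_0\big(k\cdot(w-w')\big)\dd w\dd w'
\end{align*}
and $\delta_0$ is the Dirac mass. We will see that the series converges absolutely for large $N$.

\begin{theorem}[Lenard--Balescu correction]\label{thm:1}
Assume \eqref{eq:Penrose} and \eqref{eq:scaling}. There exists $\delta>0$, depending only on $\theta$, such that for all large $N$ and all $0\le t\le N^\delta$,
\begin{equation}\label{eq:main}
\Big|\sum_{p\in\Z^3}\phi(\hbar p)\big(n_p(t)-n_p\big)-t\,Q_N[\phi]\Big|\le C .
\end{equation}
The constant $C$ depends only on $f$, $g$, $\phi$ and $\theta$.
\end{theorem}

At $t=N^\delta$ the theorem determines the rate $Q_N[\phi]$ up to $O(N^{-\delta})$. It therefore resolves the screening and exchange effects, which are of order one. Note that the observable $\sum_p\phi(\hbar p)a_p^*a_p$ has fluctuations of order $\sqrt N$, far larger than the effect in \eqref{eq:main}.

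\subsection{The Coulomb logarithm}
Let $f_N(t)=N^{-1}\sum_pn_p(t)\,\delta_{\hbar p}$ be the velocity distribution of the gas.

\begin{theorem}[Coulomb logarithm]\label{thm:2}
Under the same assumptions,
\begin{equation}\label{eq:log}
Q_N[\phi]=\log(1/\hbar)\int\phi\,Q_{\rm L}(f)+O(1).
\end{equation}
Consequently, for $0\le t\le N^\delta$ and in the sense of tempered distributions,
$$f_N(t)=f_N(0)+\frac{t\log(1/\hbar)}N\,Q_{\rm L}(f)+O\Big(\frac{1+t}N\Big).$$
\end{theorem}

In our units the Debye length and the size of the box are of order one, and the de Broglie wavelength is of order $\hbar$. Hence $\log(1/\hbar)$ is the value predicted by plasma physics. If $\lambda$ is fixed, we obtain the Landau--Fermi--Dirac operator with $\ell=\frac13\log N+O(1)$. If $\lambda\to0$, we obtain Landau's original operator.

\subsection{Ideas of the proofs}
We represent $\Gamma(0)$ as the vacuum of a doubled Fock space, whose number operator $\cN$ counts excitations. The generator of the dynamics has a part $\bH$ which is quadratic in particle-hole pairs. Treating the pairs as bosons, it reproduces the linearized Hartree equation. The remaining terms are small only when $\cN$ is less than a small power of $N$. This is the situation of \cite{NS}, where one introduces cut-offs $1(\cN\le m)$, averages over $m$ as in \cite{BNNS}, and iterates the procedure.

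Two obstacles prevent us from using these cut-offs directly. Because of the Coulomb singularity, $\bH$ creates pairs with an amplitude of norm $\hbar^{-1/2}$, which becomes logarithmic only after integration in time. Moreover, a Gronwall estimate for $\cN$ loses a factor $e^{Ct}$. We therefore cut off a different operator $A(t)$. It consists of $\cN$ and a correction which solves the linearized equation, and it is almost conserved. Corrections of a counting functional go back to Pickl \cite{Pickl}. The new point is that $A(t)$ can be made larger than $\cN/2$ on the whole Fock space, for polynomially long times.

Instead of an averaged cut-off we use a function of $A(t)$ which saturates above a level $M$, and instead of iterating we take a high power of it. This shows that $\cN>M$ has probability $O(N^{-20})$. The same correction, applied to the time derivative of the observable, then reduces the left side of \eqref{eq:main} to an explicit vacuum expectation.

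\medskip
\noindent{\bf Organization of the paper.} Sections \ref{sec:Hartree} and \ref{sec:Bog} deal with the linear theory. We transform the many-body dynamics in Section \ref{sec:trans} and prove the operator bounds in Section \ref{sec:op}. Theorems \ref{thm:1} and \ref{thm:2} are proved in Sections \ref{sec:thm1} and \ref{sec:thm2}.

\medskip
\noindent{\bf Notation.} We put $T=N^\delta$ and always take $N$ large. The symbol $C_T$ stands for a quantity $CT^c$, where $c$ does not depend on $\delta$; it absorbs powers of $\log N$. We will decrease $\delta$ finitely many times. The index $k$ runs over $\Z^3\setminus\{0\}$, $\jp x=(1+|x|^2)^{1/2}$, and
$$w_p=\hbar(p+k/2),\quad \omega_p=k\cdot w_p,\quad \kappa_k=\min\{|k|,\hbar^{-1}\},\quad \mu_k=\frac{\kappa_k}{|k|^2},\quad\Lambda=\hbar^{-5/2}.$$
We will often use that $\hbar^{1/4}+(N\hbar^2)^{-1/2}\le CN^{-\theta}$ and, for $R\ge1$,
\begin{equation}\label{eq:mu}
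\sum_k\mu_k^2\le\frac C\hbar,\quad\sum_{|k|>\Lambda}\mu_k^2\le C\hbar^{1/2},\quad\sum_{|k|\ge R}\mu_k^4\le\frac CR,\quad\jp{\hbar k}\mu_k\le\frac C{|k|}.
\end{equation}

\section{Linearized Hartree equation}\label{sec:Hartree}

\subsection{Lattice sums}
The velocities lie on a lattice of mesh $\hbar$. For $|k|\sim\hbar^{-1}$ our phases oscillate on that same scale, so sums can be replaced by integrals only on average over $k$. Put
$$\varrho(y)=\jp y^{-3}\jp{\hbar y}^{-1},\qquad r_k(t)=\sum_{j\in\Z^3\setminus\{0\}}\varrho(tk+2\pi j/\hbar),\qquad e_k=\int_{-T}^Tr_k(t)\dd t .$$
Let $h$ be smooth and sufficiently decaying, with $|\widehat h|\le B\varrho$. One can always take $B=C\|h\|_{W^{4,1}}$. Poisson's formula gives
\begin{equation}\label{eq:Poisson}
\big|\Sigma_k[h](t)-\widehat h(tk)\big|\le B\,r_k(t),\qquad\text{where}\quad\Sigma_k[h](t)=\hbar^3\sum_ph(w_p)e^{-it\omega_p}.
\end{equation}
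The same holds for any translate of the lattice.

\begin{lemma}[Discretization error]\label{lem:alias}
We have $\mu_ke_k\le C\hbar T^2$. For every nonincreasing function $a\ge0$,
$$\sum_ka(|k|)\,e_k\le C_T\,\hbar^3\sum_ka(|k|).$$
\end{lemma}

\begin{proof}
We always have $r_k\le C$, and the terms with $|j|\ge\hbar|tk|$ contribute at most $C\hbar^3$ to $r_k(t)$. Hence $e_k\le C\hbar^3T$ if $|k|T\le\hbar^{-1}$. Otherwise $\mu_k\le\hbar T$ and $e_k\le CT$. This proves the first bound.

Now let $R\ge1$. There are at most $C(\hbar R|t|)^3$ nonzero $j$ with $|j|<\hbar R|t|$. For each of them, the sum of $\varrho(tk+2\pi j/\hbar)$ over $k$ is at most $C(1+|t|^{-3})\log(1/\hbar)$. Thus $\sum_{|k|\le R}r_k(t)\le C\hbar^3R^3\jp t^3\log(1/\hbar)$. Integrating in $t$, we get the second bound when $a$ is an indicator function. The general case follows by superposition.
\end{proof}

All pair amplitudes will be dominated by
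$$\chi_k(p)=\hbar^{3/2}\big(\jp{\hbar p}^{-4}+\jp{\hbar(p+k)}^{-4}\big),\qquad\sum_p\chi_k(p)^2\le C .$$
We write $\widetilde\chi_k$ for the same expression with the exponent $-3$ in place of $-4$.

\begin{lemma}[Gain from oscillations]\label{lem:osc}
We have
$$\sum_{|k|\le\Lambda}|k|^{-2}\sum_{p,q}\widetilde\chi_k(p)^2\widetilde\chi_k(q)^2\min\big\{T,|\omega_p-\omega_q|^{-1}\big\}\le C_T .$$
\end{lemma}

\begin{proof}
Let $\tau$ run over the numbers $2^{-i}T$, $i\ge0$. For real $x$,
$$\min\{T,|x|^{-1}\}\le C\sum_\tau\tau^{-1}\Big|\int_0^\tau e^{isx}\dd s\Big|^2,$$
as one sees by keeping the largest $\tau$ with $\tau|x|\le1$. Write $\widetilde\chi_k(p)^2=\hbar^3h(w_p)$, where $\|h\|_{W^{4,1}}\le C$. By \eqref{eq:Poisson}, the sum over $p,q$ is bounded by
$$C\sum_\tau\int_{-\tau}^\tau|\Sigma_k[h](s)|^2\dd s\le C\sum_\tau\min\big\{\tau,|k|^{-1}+e_k\big\}\le C_T\big(|k|^{-1}+e_k\big).$$
By Lemma \ref{lem:alias}, the sum over $k$ is at most $C_T(\log\Lambda+\hbar^3\Lambda)\le C_T$.
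\end{proof}

\subsection{The Volterra equation}
For a smooth function $\psi$ with $\|\psi\|_*:=\|\psi\|_{W^{4,\infty}}<\infty$, define
$$\cK^\psi(t)=i\hK(k)\,\widehat{\psi D_kf}(tk),\qquad\cK^\psi_\flat(t)=i\hK(k)\,\Sigma_k[\psi D_kf](t).$$
The subscript $\flat$ will always mark lattice quantities. Let $y^\psi$ and $y^\psi_\flat$ solve
$$y^\psi=\cK^\psi+\cK^1*y^\psi,\qquad y_\flat^\psi=\cK_\flat^\psi+\cK_\flat^1*y_\flat^\psi,$$
where $*$ is the convolution on $[0,\infty)$. Note that $y^1$ and $y^1_\flat$ are the resolvent kernels of these equations, and that $\epsilon_\hbar(k,\omega)=1-\int_0^\infty e^{i\omega t}\cK^1(t)\dd t$.

\begin{lemma}[Uniform stability]\label{lem:Volterra}
For all $k$,
\begin{gather}
\|y^\psi\|_\infty+|k|\int_0^\infty(1+|k|t)\,|y^\psi(t)|\dd t\le C\mu_k\|\psi\|_*,\label{eq:y}\\
\|y_\flat^\psi-y^\psi\|_{L^1(0,T)}\le C\mu_ke_k\|\psi\|_* .\label{eq:yflat}
\end{gather}
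Moreover $|\epsilon_\hbar(k,\omega)^{-1}-1|\le C|k|^{-2}$ for real $\omega$.
\end{lemma}

\begin{proof}
Since $\|D_kf\|_{W^{4,1}}\le C\kappa_k$, we have $|\cK^\psi(t)|\le C\mu_k\|\psi\|_*\jp{tk}^{-4}$. So the norm of $\cK^1$ in the convolution algebra $L^1(\R_+,(1+|k|t)\dd t)$ is at most $C|k|^{-2}$. For large $|k|$, a Neumann series bounds $y^1$ in this algebra.

For each of the finitely many other $k$, the kernel $\cK^1$ converges in this algebra to $-gt\widehat f(tk)$ as $\hbar\to0$. We use the weighted Paley--Wiener theorem \cite[Chapter 4]{GLS}: a kernel in this algebra has a resolvent in the algebra if its Laplace transform omits the value $1$ on the closed right half-plane. By \eqref{eq:Penrose} this applies to the limit, and the invertible elements form an open set. Thus $y^1$ is bounded in the algebra for all $k$, and \eqref{eq:y} follows from $y^\psi=\cK^\psi+y^1*\cK^\psi$. The last claim follows from $\epsilon_\hbar(k,\omega)^{-1}=1+\int_0^\infty e^{i\omega t}y^1(t)\dd t$.

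Finally, \eqref{eq:Poisson} gives $\|\cK_\flat^\psi-\cK^\psi\|_{L^1(0,T)}\le C\mu_ke_k\|\psi\|_*$. By Lemma \ref{lem:alias}, $\mu_ke_k$ is small uniformly in $k$. A Neumann series in $L^1(0,T)$ then gives \eqref{eq:yflat}.
\end{proof}

\section{Bogoliubov equation}\label{sec:Bog}

Put $v_p=\sqrt\lambda\,f_0(\hbar p)$ and $u_p=\sqrt{1-v_p^2}$. For fixed $k$ we consider vectors $\xi=(\xi^+_p,\xi^-_p)_{p\in\Z^3}$, with the indefinite form and the norm
$$[\zeta,\xi]=\jp{\zeta^+,\xi^+}-\jp{\zeta^-,\xi^-},\qquad|\xi|_k=\sup_{p,\pm}\frac{|\xi_p^\pm|}{\chi_k(p)} .$$
Inner products are antilinear in the first argument. A function $\psi$ acts on such vectors as multiplication by $\psi(w_p)$, and $\omega$ acts as multiplication by $\omega_p$. Define
$$\alpha_k=N^{-1/2}(u_pv_{p+k},\,v_pu_{p+k}),\qquad\beta_k=N^{-1/2}(v_pu_{p+k},\,u_pv_{p+k}).$$
By \eqref{eq:scaling}, $u_p$ is a Lipschitz function of $v_p$. Hence
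\begin{equation}\label{eq:ab}
|\alpha_k|_k+|\beta_k|_k\le C,\qquad|\alpha_k-\beta_k|_k\le C\hbar\kappa_k .
\end{equation}
Also $(\alpha^+_{k,p})^2=\hbar^3S_k(w_p)$, and
\begin{equation}\label{eq:forms}
[\alpha_k,\psi\beta_k]=[\beta_k,\psi\alpha_k]=0,\quad
[\alpha_k,\psi\alpha_k]=-[\beta_k,\psi\beta_k]=\hbar^4\sum_p(\psi D_kf)(w_p).
\end{equation}
The Bogoliubov equation for the pair amplitudes is $\partial_t\xi=\sL_k\xi$, where
$$\sL_k=-i\omega+\sV_k,\qquad\sV_k\xi=\frac{i\hK(k)}\hbar\Big([\alpha_k,\xi]\,\alpha_k-[\beta_k,\xi]\,\beta_k\Big).$$

\begin{lemma}[Bogoliubov flow]\label{lem:flow}
For $|t|\le T$,
\begin{equation}\label{eq:flow}
|\sV_ke^{t\sL_k}\xi|_k\le C\mu_k|\xi|_k,\qquad|e^{t\sL_k}\xi|_k\le(1+C\mu_k|t|)\,|\xi|_k .
\end{equation}
For $0\le t\le T$,
\begin{equation}\label{eq:explicit}
e^{t\sL_k}(\psi\alpha_k)=e^{-it\omega}\Big(\psi+\int_0^te^{is\omega}y^\psi_\flat(s)\dd s\Big)\alpha_k .
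\end{equation}
\end{lemma}

\begin{proof}
Let $t\ge0$. For $\gamma\in\{\alpha_k,\beta_k\}$ put $x_\gamma(t)=[\gamma,e^{t\sL_k}\xi]$. Duhamel's formula and \eqref{eq:forms} give
$$x_\gamma(t)=[\gamma,e^{-it\omega}\xi]+(\cK^1_\flat*x_\gamma)(t).$$
The resolvent $y^1_\flat$ is bounded in $L^1(0,T)$ by Lemmas \ref{lem:alias} and \ref{lem:Volterra}. Using \eqref{eq:ab}, we get $|x_\beta|\le C|\xi|_k$ and $|x_\alpha-x_\beta|\le C\hbar\kappa_k|\xi|_k$. Since
$$x_\alpha\alpha_k-x_\beta\beta_k=(x_\alpha-x_\beta)\alpha_k+x_\beta(\alpha_k-\beta_k),$$
the first bound in \eqref{eq:flow} follows. Duhamel's formula gives the second. For negative times the Volterra kernel is $-\cK^1_\flat(-t)=\overline{\cK^1_\flat(t)}$, so the same proof applies. If $\xi=\psi\alpha_k$, then $x_\beta=0$ and $i\hbar^{-1}\hK(k)x_\alpha=y_\flat^\psi$, which gives \eqref{eq:explicit}.
\end{proof}

\section{Transformation of the many-body dynamics}\label{sec:trans}

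We first replace $\hK(k)$ by $\hK(k)1(|k|\le\Lambda')$ for some $\Lambda'\ge\Lambda$. All estimates will be uniform in $\Lambda'$, and we let $\Lambda'\to\infty$ at the end.

Consider the fermionic Fock space over $\mathfrak H=\ell^2(\Z^3)\oplus\ell^2(\Z^3)$, with annihilation operators $c_p,d_p$, vacuum $\Omega$ and number operator $\cN$. The operators
$$a_p=u_pc_p+v_pd_p^*,\qquad b_p=u_pd_p-v_pc_p^*$$
satisfy the canonical anticommutation relations. They form a Fock representation, because $\sum_pv_p^2<\infty$. On the algebra generated by the $a_p$, the vector $\Omega$ represents $\Gamma(0)$ \cite{AW,BJPSS}. Therefore
$$n_p(t)=\jp{\Phi(t),a_p^*a_p\Phi(t)},\qquad\Phi(t)=e^{-it\cG}\Omega,\qquad\cG=\hbar^{-1}\big(H_N(a)-H_N(b)\big).$$
The operator $\cN_{\rm ph}=\sum_p(a_p^*a_p+b_p^*b_p)$ is conserved. Each of $\cN$ and $\cN_{\rm ph}$ is a quadratic expression in the other set of operators, with a bounded diagonal part, a pairing kernel of norm $O(\sqrt N)$ and a constant $O(N)$. This gives the rough bound
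\begin{equation}\label{eq:rough}
\|\cN^j\Phi(t)\|\le C_j\|(\cN_{\rm ph}+N)^j\Omega\|\le C_jN^j .
\end{equation}

Colons denote normal ordering in $c$ and $d$, and $\Re X=(X+X^*)/2$ for operators. Introduce the pair operators
$$B^+_{k,p}=c_p^*d^*_{p+k},\qquad B^-_{k,p}=d_pc_{p+k},\qquad P_k(\xi)=\sum_{p,\pm}\xi_p^\pm B^\pm_{k,p}.$$
Then
\begin{equation}\label{eq:rho}
\frac1{\sqrt N}\sum_pa_p^*a_{p+k}=P_k(\alpha_k)+\mathcal T_k,\qquad
\frac1{\sqrt N}\sum_pb^*_{p+k}b_p=P_k(\beta_k)+\mathcal T_k' .
\end{equation}
Both $\mathcal T_k$ and $\mathcal T'_k$ have the form $N^{-1/2}\sum_p(s_pc_p^*c_{p+k}+s_p'd^*_{p+k}d_p)$ with $|s_p|,|s_p'|\le1$.

\begin{lemma}[Transformed generator]\label{lem:gen}
We have $\cG=\cL_0+\bH+\cE+\cW$, where
\begin{align*}
\cL_0&=\frac\hbar2\sum_p|p|^2(c_p^*c_p-d_p^*d_p),\\
\bH&=\frac1{2\hbar}\sum_k\hK(k)\Re\no{P_k(\alpha_k-\beta_k)^*P_k(\alpha_k+\beta_k)},\\
\cE&=\frac1\hbar\sum_k\hK(k)\Re\no{\big(P_k(\alpha_k)^*\mathcal T_k-P_k(\beta_k)^*\mathcal T_k'\big)}-\frac1\hbar\sum_pX_p(c_p^*c_p-d_p^*d_p),\\
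\cW&=\frac1{2\hbar}\sum_k\hK(k)\no{\big(\mathcal T_k^*\mathcal T_k-\mathcal T_k'^*\mathcal T_k'\big)},
\end{align*}
and $X_p=N^{-1}\sum_k\hK(k)n_{p+k}=O(\hbar^2)$. Moreover, with $\cO=\sum_p\phi(\hbar p)a_p^*a_p$ and $\psi_k=D_k\phi$,
\begin{equation}\label{eq:dO}
i[\cG,\cO]=-\frac i{2N}\sum_{k,p,q}\hK(k)\big(\psi_k(w_p)-\psi_k(w_q)\big)\no{a^*_{p+k}a_q^*a_{q+k}a_p}.
\end{equation}
\end{lemma}

\begin{proof}
Apply Wick's theorem to $W(a)$ and $W(b)$. The Hartree contractions vanish because $\hK(0)=0$, and the constants cancel in the difference. The exchange contractions give the term with $X_p$, since $a_p^*a_p-b_p^*b_p=c_p^*c_p-d_p^*d_p$. The same identity gives $\cL_0$. The normal-ordered quartic terms are expanded by \eqref{eq:rho}.

Formula \eqref{eq:dO} without the colons is a direct computation. A contraction in it forces $p=q$, and then the coefficient vanishes.
\end{proof}

For finite $\Lambda'$, the operator $(\cG-\cL_0)(\cN+1)^{-2}$ is bounded. Also $\cL_0$ commutes with $\cN$, and all kernels which we commute with $\cL_0$ stay in $\ell^2$. Hence the time derivatives below are justified on $\bigcap_jD(\cN^j)$, in the interaction picture of $\cL_0$.

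\section{Operator bounds on Fock space}\label{sec:op}

\subsection{Monomials}
A monomial is a normal-ordered product of creation and annihilation operators, summed against a kernel $A$. We call the variables of $A$ its legs. If there are $i$ creation and $i'$ annihilation legs, the monomial $X$ satisfies the standard bound
\begin{equation}\label{eq:basic}
\|X\Phi\|\le C\|A\|_{\mathfrak H^{\otimes i'}\to\mathfrak H^{\otimes i}}\,\|(\cN+1)^{(i+i')/2}\Phi\| .
\end{equation}
This norm of $A$ is at most its $\ell^2$ norm $\|A\|_2$.

Splitting the legs into two nonempty groups turns $A$ into a matrix, called a flattening of $A$. Let $\|A\|_{\rm fl}$ be the largest Schatten $4$-norm of a flattening. Contracting two kernels along some, but not all, of their legs amounts to multiplying two flattenings. The next lemma is a variant of Christiansen's estimate \cite{Chr}, and the anticommutator argument in its proof is his.

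\begin{lemma}[Quartic monomials]\label{lem:quartic}
For a monomial $X$ with four legs and a unit vector $\Phi$,
$$|\jp{\Phi,X\Phi}|\le C\|A\|_{\rm fl}\jp{\Phi,(\cN+1)\Phi}+C\|A\|_2\jp{\Phi,\cN\Phi}^{1/2}.$$
In particular, $\|X\Phi\|\le C\|A\|_2\|(\cN+1)\Phi\|$.
\end{lemma}

\begin{proof}
Let $K_n$ be the best constant in $|\jp{\Phi,X\Phi}|\le K_n\|A\|_2\jp{\Phi,(\cN+1)\Phi}$, for all quartic monomials and all $\Phi$ with at most $n$ particles. It is finite by \eqref{eq:basic}. After taking the adjoint if necessary, we may write $X=\sum_xc_x^*X_x$, where $c_x$ runs over all annihilation operators and $X_x$ is cubic. Then
$$|\jp{\Phi,X\Phi}|^2\le\jp{\Phi,\cN\Phi}\sum_x\jp{\Phi,(X_x^*X_x+X_xX_x^*)\Phi}.$$
Since $X_x$ is odd, the uncontracted terms cancel in Wick's expansion of the anticommutator. What remains are quartic and quadratic monomials whose kernels have $\ell^2$ norm at most $\|A\|_{\rm fl}^2$, and a constant bounded by $C\|A\|_2^2$. Hence
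$$|\jp{\Phi,X\Phi}|^2\le C\jp{\Phi,\cN\Phi}\Big((K_n+1)\|A\|_{\rm fl}^2\jp{\Phi,(\cN+1)\Phi}+\|A\|_2^2\Big).$$
As $\|A\|_{\rm fl}\le\|A\|_2$, this gives $K_n^2\le C(K_n+2)$. So $K_n\le C$, and the first claim follows. The second follows by polarization, because $X$ shifts $\cN$ by a fixed amount.
\end{proof}

For a family $\sA=(\sA_k^{\sigma\tau}(p,q))$ we put
$$\bQ(\sA)=\sum_{k,p,q}\sum_{\sigma,\tau=\pm}\sA_k^{\sigma\tau}(p,q)\no{(B^\sigma_{k,p})^*B^\tau_{k,q}}.$$
This is a sum of four quartic monomials with legs $p,p+k,q,q+k$. The flattening $\{p,p+k\}$ against $\{q,q+k\}$ is called direct. We say that $\sA$ has size $B$ if
$$|\sA_k^{\sigma\tau}(p,q)|\le B\mu_k\chi_k(p)\chi_k(q).$$
By \eqref{eq:ab}, $\bH=\bQ(\sH)$ with $\sH$ of size $C$.

\begin{lemma}[Kernel estimate]\label{lem:kernel}
Let $\sA$ have size $1$. Then $\|\sA\|_2\le C\hbar^{-1/2}$. Every flattening other than the direct one is block diagonal, with blocks of Hilbert--Schmidt norm at most $C\hbar$. If $\sA_k=0$ for $|k|<R$, where $R\ge1$, then $\|\sA\|_{\rm fl}\le C(\hbar^{1/4}+R^{-1/4})$.
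\end{lemma}

\begin{proof}
The first claim follows from \eqref{eq:mu}. By conservation of momentum, every flattening is block diagonal. In the direct flattening a block is specified by $k$, and its Hilbert--Schmidt norm is at most $C\mu_k$.

In the other cases a block is specified by the value of one leg, of $p-q$, or of $p+q+k$. This determines one of $p,q$ from the other one and $k$. We bound the corresponding factor $\chi_k$ by $2\hbar^{3/2}$ and sum over the remaining variables. The squared norm of the block is then at most $C\hbar^3\sum_k\mu_k^2\le C\hbar^2$.

The last claim follows from \eqref{eq:mu} for the direct flattening. For the others we use $\|\cdot\|_{\mathfrak S^4}^2\le\|\cdot\|_{\rm op}\|\cdot\|_2$.
\end{proof}

\subsection{Error terms}
We call an operator \emph{negligible} if it is a sum of a bounded number of operators $X$, each of which shifts $\cN$ by a fixed amount of modulus at most $8$ and satisfies
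$$\|X\Phi\|\le C_TN^{-\theta}\|(\cN+1)^4\Phi\| .$$
A \emph{source} is an operator of the form
\begin{equation}\label{eq:source}
\bS=\sum_{|k|\le\Lambda}\sum_{j=1}^4\mu_k\Re\no{P_k(\zeta_{kj})^*P_k(\xi_{kj})},\qquad|\zeta_{kj}|_k+|\xi_{kj}|_k\le C .
\end{equation}
Let $p_*$ denote the largest modulus of the four legs of a kernel.

\begin{lemma}[Error bounds]\label{lem:error}
{\rm(a)} If $\|\jp{\hbar p_*}\sA\|_2\le C_T$, then $[\cE+\cW,\bQ(\sA)]$ is negligible.

{\rm(b)} Up to negligible operators, $i[\cG,\cN]$ is a source, and $i[\cG,\cO]$ is the source
$$\bS^\phi=\sum_{|k|\le\Lambda}\hK(k)\Re\no{P_k(\alpha_k)^*P_k(i\psi_k\alpha_k)}.$$
\end{lemma}

\begin{proof}
The quartic monomials in $\cE$ have one annihilation leg, or are adjoints of such monomials. Their kernels map different plane waves to orthogonal vectors of $\mathfrak H^{\otimes3}$, of squared norm at most $C(N\hbar^2)^{-1}\sum_k\hK(k)^2$. With \eqref{eq:basic} and $X_p=O(\hbar^2)$, we obtain
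\begin{equation}\label{eq:E}
\|\cE\Phi\|\le CN^{-\theta}\|(\cN+1)^2\Phi\| .
\end{equation}
Hence both $\cE\,\bQ(\sA)$ and $\bQ(\sA)\,\cE$ are negligible.

Next, $|K(x)|\le C/|x|$ near the origin. Hardy's inequality, applied to the function with Fourier coefficients $|\Psi|$, gives
\begin{equation}\label{eq:Hardy}
\Big\|\sum_k|\hK(k)|\,|\Psi(p-k,q\pm k)|\Big\|_{\ell^2_{p,q}}\le C\|\jp p\Psi\|_{\ell^2_{p,q}} .
\end{equation}
Now $\cW$ is a two-body operator whose matrix elements with momentum transfer $k$ are bounded by $C|\hK(k)|/(N\hbar)$. Every term of $[\cW,\bQ(\sA)]$ contracts at least one leg of $\cW$ with a leg of $\sA$. We use \eqref{eq:Hardy} in that leg, and $\jp p\le\hbar^{-1}\jp{\hbar p}$. The resulting monomial has at most six legs, and the norm in \eqref{eq:basic} is at most $C(N\hbar^2)^{-1}\|\jp{\hbar p_*}\sA\|_2$. This proves (a).

For (b), note that $\cL_0$ and $\cW$ commute with $\cN$, and that $[\cE,\cN]$ is negligible by \eqref{eq:E}. Since $[\cN,B^\pm_{k,p}]=\pm2B^\pm_{k,p}$, the part $|k|\le\Lambda$ of $i[\bH,\cN]$ is a source. The part $|k|>\Lambda$ has a kernel of norm at most $C\hbar^{1/4}$ by \eqref{eq:mu}, so it is negligible.

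Finally, expand \eqref{eq:dO} as in \eqref{eq:rho}. We have $|\psi_k|\le C\kappa_k$. So the terms with two pair operators give $\bS^\phi$ and, as before, a negligible tail. The terms with one pair operator are bounded as in \eqref{eq:E}, because $|\psi_k|\le C/\hbar$. The terms with no pair operator form a two-body operator. Each of its terms has matrix elements bounded by $C(N\hbar)^{-1}|\hK(k)||\phi(\hbar p)|$, where $p$ is one of the legs. Since $\jp p|\phi(\hbar p)|\le C/\hbar$, its norm is at most $C(N\hbar^2)^{-1}$ by \eqref{eq:Hardy}.
\end{proof}

\subsection{Evolution of sources}
For a source \eqref{eq:source}, let $\bS(s)$ be obtained by replacing $\zeta_{kj}$ and $\xi_{kj}$ with $\zeta_{kj}(s)=e^{s\sL_k}\zeta_{kj}$ and $\xi_{kj}(s)=e^{s\sL_k}\xi_{kj}$. Put
$$\bI(t)=\int_0^t\bS(s)\dd s=\bQ(\sI(t)).$$
In Wick's expansion of a product of two operators $\bQ$, we call a term \emph{direct} if it contracts only whole pairs $B^\pm$ with whole pairs. The fully contracted terms which are not direct are called \emph{exchange} terms.

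\begin{lemma}[Bogoliubov approximation]\label{lem:main}
For $|t|\le T$ we have $\|\sI(t)\|_2\le C_T$ and
\begin{equation}\label{eq:key}
i[\cG,\bI(t)]=\bS(t)-\bS+\sigma(t)+\text{negligible},
\end{equation}
where $\sigma(t)$ is a real number with $|\sigma(t)|\le C_T$. Moreover,
$$\sigma(t)=\sigma^{\rm dir}(t)+\sigma^{\rm ex}(t)+O(C_T\hbar^{1/3}).$$
Here
$$\sigma^{\rm dir}(t)=\sum_{k,j}\mu_k\Re\Big(\jp{\zeta_{kj}^+(t),\xi^+_{kj}(t)}-\jp{\zeta_{kj}^+,\xi^+_{kj}}\Big),$$
and $\sigma^{\rm ex}(t)$ is the sum of the exchange terms in
$$\int_0^t\jp{\Omega,i[\bH,e^{is\cL_0}\bS e^{-is\cL_0}]\Omega}\dd s .$$
\end{lemma}

\begin{proof}
{\bf The kernel.} Let $\sA(s)$ be the kernel of $\bS(s)$. By \eqref{eq:flow}, both $\sA(s)$ and $\sI(t)$ have size $C_T$, and
$$\partial_s\sA=-i(\omega_q-\omega_p)\sA+\sC(s),\qquad|\sC_k(s;p,q)|\le C_T\mu_k^2\chi_k(p)\chi_k(q).$$
Put $E(t)=\int_0^te^{-is(\omega_q-\omega_p)}\dd s$, so that $|E(t)|\le2\min\{T,|\omega_p-\omega_q|^{-1}\}$. Then
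\begin{equation}\label{eq:I}
\sI(t)=E(t)\sA(0)+\int_0^tE(t-s)\,\sC(s)\dd s .
\end{equation}
We have $\jp{\hbar p_*}\chi_k(p)\chi_k(q)\le C\jp{\hbar k}\widetilde\chi_k(p)\widetilde\chi_k(q)$. Hence Lemma \ref{lem:osc} and \eqref{eq:mu} give
\begin{equation}\label{eq:three}
\big\|\jp{\hbar p_*}|E|^{1/2}\sA(0)\big\|_2+\big\|\jp{\hbar p_*}\sC(s)\big\|_2+\big\||E|^{1/2}\sH\big\|_2\le C_T .
\end{equation}
For the part $|k|>\Lambda$ of $\sH$ we simply used $|E|\le T$. It follows that $\|\jp{\hbar p_*}\sI(t)\|_2\le C_T$. By Lemma \ref{lem:error}, $[\cE+\cW,\bI(t)]$ is negligible.

\medskip\noindent{\bf The commutator.} We have exactly $i[\cL_0,P_k(\xi)]=P_k(-i\omega\xi)$. The direct terms of the commutator with $\bH$ are those which one obtains by treating the pairs as bosons, with $[P_k(\zeta)^*,P_{k'}(\xi)]=\delta_{kk'}[\zeta,\xi]$. In that computation $i[\bH,P_k(\xi)]=P_k(\sV_k\xi)$, and the product $P_k(\zeta)^*P_k(\xi)$ differs from its normal ordering by $\jp{\zeta^+,\xi^+}$. So the direct part of $i[\bH,\no{P_k(\zeta)^*P_k(\xi)}]$ is
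$$\no{P_k(\sV_k\zeta)^*P_k(\xi)}+\no{P_k(\zeta)^*P_k(\sV_k\xi)}+\jp{(\sV_k\zeta)^+,\xi^+}+\jp{\zeta^+,(\sV_k\xi)^+}.$$
Adding the contribution of $\cL_0$ and integrating in $s$, we obtain $\bS(t)-\bS+\sigma^{\rm dir}(t)$.

Consider a term of $[\bH,\bI(t)]$ which is neither direct nor fully contracted. Its kernel is a product of two flattenings, at least one of which is not direct. By Lemma \ref{lem:kernel}, its $\ell^2$ norm is at most $C_T\,\hbar\cdot\hbar^{-1/2}$. Such a term is negligible by \eqref{eq:basic}. This proves \eqref{eq:key} with $\sigma(t)=\jp{\Omega,i[\bH,\bI(t)]\Omega}$.

\medskip\noindent{\bf The constant.} The number $\sigma(t)$ is a finite sum of full contractions of $\sH$ with $\sI(t)$. Up to a sign, $\omega_q-\omega_p$ is the $\cL_0$-energy of the four legs, so its modulus is the same in the two kernels. Insert \eqref{eq:I} and use the Cauchy--Schwarz inequality with \eqref{eq:three}. This gives $|\sigma(t)|\le C_T$.

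The exchange terms coming from $E(t)\sA(0)$ add up to $\sigma^{\rm ex}(t)$. In those coming from $\sC$, each $\sC_k$ is paired with one block of a non-direct flattening of $\sH$. We use Lemma \ref{lem:kernel} for $|k|\le R$ and \eqref{eq:three} for $|k|>R$. These terms are then bounded by
$$C_T\sum_{|k|\le R}\hbar\mu_k^2+C_T\Big(\sum_{|k|>R}\mu_k^4\Big)^{1/2}\le C_T\big(\hbar R+R^{-1/2}\big).$$
It remains to take $R=\hbar^{-2/3}$.
\end{proof}

\section{Proof of Theorem \ref{thm:1}}\label{sec:thm1}

We write $\cD X=\partial_tX+i[\cG,X]$. By \eqref{eq:key}, if $t_0$ is fixed and $|t_0-t|\le T$, then
\begin{equation}\label{eq:DI}
\cD\,\bI(t_0-t)=-\bS+\sigma(t_0-t)+\text{negligible}.
\end{equation}

\subsection{Step 1: An almost conserved number operator}

\begin{lemma}\label{lem:A}
There are symmetric operators $A_0(t)$, $0\le t\le T$, which are sums of quartic monomials and a constant, such that $\cD(\cN+A_0)$ is negligible and
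$$A_0(t)\ge-\tfrac12\cN-C_T,\qquad\|A_0(t)\Phi\|\le C_T\|(\cN+1)\Phi\| .$$
\end{lemma}

\begin{proof}
Let $\bS$ be the source which represents $i[\cG,\cN]$ in Lemma \ref{lem:error}, written as in \eqref{eq:source}. Let $R=C_0T^4$ with a large constant $C_0$. Define a second source by
$$\bS'=\frac12\sum_{|k|\le R}\sum_j\mu_k\Big(\no{P_k(\zeta_{kj})^*P_k(\zeta_{kj})}+\no{P_k(\xi_{kj})^*P_k(\xi_{kj})}\Big).$$
Denote by $\bI'$ and $\sigma'$ the objects associated with $\bS'$, and put
\begin{multline*}
A_0(t)=\bI(T-t)+\bI'(T-t)-\bI'(-t)\\
-\int_0^t\big(\sigma(T-s)+\sigma'(T-s)-\sigma'(-s)\big)\dd s .
\end{multline*}
By \eqref{eq:DI}, all sources and constants cancel in $\cD(\cN+A_0)$. The norm bound follows from Lemmas \ref{lem:quartic} and \ref{lem:main}.

For the lower bound, first consider the part $|k|>R$ of $\bI(T-t)$. By \eqref{eq:flow} its kernel has size $CT$, and its $\ell^2$ norm is at most $C_T$. By Lemmas \ref{lem:quartic} and \ref{lem:kernel}, this part is bounded below by
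$$-\Big(CT\big(\hbar^{1/4}+R^{-1/4}\big)+\tfrac14\Big)(\cN+1)-C_T\ge-\tfrac12\cN-C_T .$$

For the other part, put $B^*=\sum_p\xi^+_pB^+_{k,p}$. Then
$$[B,B^*]=\sum_p|\xi_p^+|^2\big(1-c_p^*c_p-d_{p+k}^*d_{p+k}\big),$$
and hence
$$\no{P_k(\xi)^*P_k(\xi)}=P_k(\xi)^*P_k(\xi)-[B,B^*]\ge-\|\xi^+\|_2^2 .$$
We have $\bI'(T-t)-\bI'(-t)=\int_{-t}^{T-t}\bS'(s)\dd s$. For $s<0$, the last inequality gives $\bS'(s)\ge-C_T$. For $s\ge0$, we add to $\bS'(s)$ the part $|k|\le R$ of $\bS(s)$. The sum equals
$$\frac12\sum_{|k|\le R}\sum_j\mu_k\no{P_k\big(\zeta_{kj}(s)+\xi_{kj}(s)\big)^*P_k\big(\zeta_{kj}(s)+\xi_{kj}(s)\big)}\ge-C_T .$$
This proves the lower bound.
\end{proof}

\subsection{Step 2: Truncation in the number of excitations}

\begin{lemma}\label{lem:few}
If $\delta$ is small enough, then $\|(\cN+1)^4\Phi(t)\|\le C_T$ for $0\le t\le T$.
\end{lemma}

\begin{proof}
Put $M=N^{\theta/4}$ and $m=T^c$, where the fixed exponent $c$ exceeds those of the constants $C_T$ in Lemma \ref{lem:A}. Let
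$$\cM=\cN+m,\qquad A(t)=\cM+A_0(t).$$
Then $\frac12\cM\le A\le C_T\cM$, so $A$ is self-adjoint with form domain $D(\cN^{1/2})$.

\medskip\noindent{\bf Weighted estimates.} A weight is an operator $\cM^a(\cM+M)^b$ with real exponents $a,b$. If $\nu$ is a positive multiple of a weight, we write $X=O(\nu)$ when $\|wX\nu^{-1}w^{-1}\|\le C_w$ for every fixed weight $w$ and all large $N$. These orders multiply under composition.

Every weight satisfies $|w(n+i)/w(n)-1|\le C_w/(n+m)$ for $|i|\le8$. So Lemma \ref{lem:A} gives
$$A=O(C_T\cM),\qquad\cD A=O(C_TM^{-4}\cM^4),\qquad\|wAw^{-1}-A\|\le m/4 .$$
The last bound shows that $\Re\big(w(A+z)w^{-1}\big)\ge\frac14(\cM+z)$ for $z\in\{0,M\}$. By the Lax--Milgram lemma,
$$\big\|(\cM+z)^{1/2}w(A+z)^{-1}w^{-1}(\cM+z)^{1/2}\big\|\le4 .$$
Replacing $w$ by $w(\cM+z)^{-1/2}$, we find $(A+z)^{-1}=O((\cM+z)^{-1})$.

\medskip\noindent{\bf The cut-off.} Put
$$Y=M(A+M)^{-1},\qquad G=1-Y^3,\qquad\nu=\frac{\cM}{\cM+M}.$$
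Then $Y=O(1-\nu)$ and $1-Y=M^{-1}AY=O(C_T\nu)$. Hence $G=O(C_T\nu)$. In the other direction, $(1-Y)^{-1}=1+MA^{-1}=O(\nu^{-1})$. Since $0\le1-Y\le G$ and these two operators commute, we get for every fixed integer $j\ge1$
\begin{equation}\label{eq:compare}
\|\nu^j\Phi\|\le C\|(1-Y)^j\Phi\|\le C\|G^j\Phi\| .
\end{equation}
From $\cD Y=-M^{-1}Y(\cD A)Y$ we obtain
$$\cD G=O\big(C_TM^{-5}\cM^4(1-\nu)^4\big)=O(C_TM^{-1}\nu^4)=O(C_TM^{-1}\nu).$$
Thus the growth of the error terms for $\cN>M$ is compensated by the saturation of $G$. With \eqref{eq:compare} it follows that
$$\frac{\rm d}{{\rm d}t}\|G^j\Phi(t)\|\le\|\cD(G^j)\Phi(t)\|\le C_T^jM^{-1}\|G^j\Phi(t)\| .$$
Fix $j\ge80/\theta$, and take $\delta$ so small that $TC_T^j\le M$. By Gronwall's inequality and \eqref{eq:compare},
$$\|\nu^j\Phi(t)\|\le C\|G(0)^j\Omega\|\le(C_T/M)^j .$$

\medskip\noindent{\bf Removing the cut-off.} Since $\min\{\cN,M\}\le2M\nu$, we have shown that $\|\min\{\cN,M\}^j\Phi(t)\|\le C_T^j$. H\"older's inequality then gives
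$$\|1(\cN\le M)\,\cN^4\Phi(t)\|\le C_T .$$
If $\delta$ is small enough that $C_T\le M^{1/2}$, we also get $\|1(\cN>M)\Phi(t)\|\le N^{-10}$. By \eqref{eq:rough},
$$\|1(\cN>M)\,\cN^4\Phi(t)\|^2\le N^{-10}\|\cN^8\Phi(t)\|\le CN^{-2}.$$
The two bounds prove the lemma.
\end{proof}

\subsection{Step 3: Reduction to a vacuum expectation}
By Lemma \ref{lem:few}, every negligible operator has expectation $O(C_TN^{-\theta})$ in $\Phi(s)$ for $s\le T$. From now on $\bI$ and $\sigma$ refer to the source $\bS^\phi$. Fix $t\le T$. By Lemma \ref{lem:error} and \eqref{eq:DI},
$$\frac{\rm d}{{\rm d}s}\big\langle\Phi(s),\big(\cO+\bI(t-s)\big)\Phi(s)\big\rangle=\sigma(t-s)+O(C_TN^{-\theta}).$$
We have $\bI(0)=0$ and $\jp{\Omega,\bI(t)\Omega}=0$. Integrating over $[0,t]$, we obtain
\begin{equation}\label{eq:reduced}
\sum_p\phi(\hbar p)\big(n_p(t)-n_p\big)=\int_0^t\big(\sigma^{\rm dir}(s)+\sigma^{\rm ex}(s)\big)\dd s+O(C_TN^{-\theta}).
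\end{equation}

Now let $\Lambda'\to\infty$ at fixed $N$. On each particle sector, the regularized Hamiltonians converge to $H_N$ on $H^2$ by \eqref{eq:Hardy}. So the propagators converge strongly. The particle number is conserved and has finite mean, hence the left side of \eqref{eq:reduced} converges. On the right side only $\sigma^{\rm ex}$ depends on $\Lambda'$, through an absolutely convergent series. Therefore \eqref{eq:reduced} holds for the exact Coulomb interaction.

\subsection{Step 4: The direct term}
Write $\psi=\psi_k$, so that $\|\psi\|_*\le C\kappa_k$. By \eqref{eq:explicit},
$$\sigma^{\rm dir}(t)=-\sum_{|k|\le\Lambda}\hK(k)\Im J^\flat_k(t),$$
where
$$J^\flat_k(t)=\hbar^3\sum_pS_k(w_p)\overline{\Big(1+\int_0^te^{is\omega_p}y^1_\flat\dd s\Big)}\Big(\psi(w_p)+\int_0^te^{is\omega_p}y_\flat^\psi\dd s\Big).$$
Let $J_k(t)$ be the same expression with the sum replaced by an integral and $y_\flat$ by $y$.

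Expand the product. The term $S_k\psi$ is real. The other three terms are time integrals of the functions $y_\flat$ against $\Sigma_k[S_k\psi]$ or $\Sigma_k[S_k]$. In these we first replace $y_\flat$ by $y$, using \eqref{eq:yflat}. We then replace the lattice sums by Fourier transforms, using \eqref{eq:Poisson} and \eqref{eq:y}. This gives $|\Im(J_k^\flat(t)-J_k(t))|\le C\kappa_k\mu_ke_k$. By Lemma \ref{lem:alias}, the total error in $\sigma^{\rm dir}(t)$ is at most
$$C\sum_k\mu_k^2e_k\le C_T\hbar^2 .$$

Next, \eqref{eq:y} shows that $J_k(\infty)$ exists and that
$$|\hK(k)|\int_0^\infty|J_k(t)-J_k(\infty)|\dd t\le C\mu_k^2|k|^{-2}\le C|k|^{-4}.$$
The right side is summable over $k$. To compute the limit, put $\widetilde\cK^\psi(\omega)=\int_0^\infty e^{i\omega t}\cK^\psi(t)\dd t$. The Volterra equation gives
$$J_k(\infty)=\int S_k(w)\,\frac{\psi(w)\,\epsilon_\hbar(k,k\cdot w)+\widetilde\cK^\psi(k\cdot w)}{|\epsilon_\hbar(k,k\cdot w)|^2}\dd w .$$
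Here $\epsilon_\hbar=1-\widetilde\cK^1$ and
$$\Im\widetilde\cK^\psi(\omega)=\pi\hK(k)\int(\psi D_kf)(w')\,\delta_0(\omega-k\cdot w')\dd w' .$$
Therefore
\begin{multline*}
-\hK(k)\Im J_k(\infty)\\
=\pi\hK(k)^2\iint\frac{\delta_0(k\cdot(w-w'))}{|\epsilon_\hbar(k,k\cdot w)|^2}\big(\psi(w)-\psi(w')\big)S_k(w)D_kf(w')\dd w\dd w' .
\end{multline*}
After symmetrization in $w$ and $w'$, this equals $q_k^{\rm dir}$. We conclude that
\begin{equation}\label{eq:direct}
\int_0^t\sigma^{\rm dir}(s)\dd s=t\sum_{|k|\le\Lambda}q_k^{\rm dir}+O(1),\qquad|q_k^{\rm dir}|\le C\frac{\mu_k^2}{|k|}.
\end{equation}
The second bound follows from \eqref{eq:y} and holds for all $k$.

\subsection{Step 5: The exchange term}
Only the purely creating and purely annihilating monomials contribute to $\jp{\Omega,[\bH,e^{is\cL_0}\bS^\phi e^{-is\cL_0}]\Omega}$. We may therefore replace $\bH$ by $\hbar^{-1}\no{(W(a)-W(b))}$, and $\bS^\phi$ by the part $|k|\le\Lambda$ of \eqref{eq:dO}. The term with $W(b)$ drops out, since it commutes with every polynomial in the $a_p$ and $a_p^*$. With $\bar n_p=1-n_p$, Wick's theorem gives
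\begin{multline*}
\big\langle\Omega,\big[\no{W(a)},\no{a^*_{p+k}a_q^*a_{q+k}a_p}\big]\Omega\big\rangle\\
=\frac{\hK(k)-\hK(p-q)}N\big(n_pn_{q+k}\bar n_{p+k}\bar n_q-\bar n_p\bar n_{q+k}n_{p+k}n_q\big).
\end{multline*}
The term with $\hK(p-q)$ is the exchange term. The last bracket equals
$$-\lambda^2\hbar\big(S_k(w_q)D_kf(w_p)-S_k(w_p)D_kf(w_q)\big).$$
Hence
\begin{equation}\label{eq:ex}
\sigma^{\rm ex}(t)=\frac{\hbar^6}2\sum_{|k|\le\Lambda}\sum_{p,q}\hK(k)\hK(p-q)\,\Xi_k(w_p,w_q)\int_0^te^{is(\omega_p-\omega_q)}\dd s .
\end{equation}

Consider the even function $\Theta_k(z)=\int\Xi_k(w,w-z)\dd w$. It vanishes to second order at $z=0$, and
\begin{equation}\label{eq:Theta}
|\partial^\gamma\Theta_k(z)|\le C_\gamma\kappa_k^2\sum_\pm\jp{z\pm\hbar k}^{-8}.
\end{equation}
For $\hbar|k|\le1$ this is clear. For $\hbar|k|\ge1$ it follows from
$$S_k(w')D_kf(w)-S_k(w)D_kf(w')=\hbar^{-1}\big(S_k(w)S_{-k}(w')-S_{-k}(w)S_k(w')\big),$$
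because $S_{\pm k}$ decays rapidly away from $\mp\hbar k/2$.

Let $\vartheta$ be a smooth radial function which vanishes near $0$ and equals $1$ for $|z|\ge1$. Put
$$h_k(z)=\frac{g^2\hbar^2}{2|k|^2}\,\vartheta(z/\hbar)\,\frac{\Theta_k(z)}{|z|^2},\qquad\tau_k=\hbar^2\jp{\hbar k}^{-4}\le C\mu_k^2 .$$
By \eqref{eq:Theta},
$$|\partial^\gamma h_k(z)|\le C_\gamma\tau_k\big(1+|z|^{-|\gamma|}\big)\sum_\pm\jp{z\pm\hbar k}^{-6}.$$
Decompose $h_k$ into a piece supported in $|z|\gtrsim1$ and dyadic pieces supported in $|z|\sim r$, with $\hbar\lesssim r\le1$. The Fourier transform of a dyadic piece is bounded by $C\tau_kr^3\jp{ry}^{-4}$, and the same bound with $r=1$ holds for the outer piece. Summing over $r$, we get $|\widehat h_k|\le C\tau_k\varrho$.

In \eqref{eq:ex}, fix $z=\hbar(p-q)$ and sum over $p$. By Poisson's formula, $\hbar^3\sum_p\Xi_k(w_p,w_p-z)$ differs from $\Theta_k(z)$ by a function which also vanishes to second order at $0$, and which obeys \eqref{eq:Theta} with an extra factor $\hbar^4$. This changes \eqref{eq:ex} by $O(T\hbar^4\sum_k\tau_k)=O(T\hbar^3)$. We are left with the sums $\hbar^3\sum_{z\in\hbar\Z^3}h_k(z)e^{isk\cdot z}$. By \eqref{eq:Poisson} and Lemma \ref{lem:alias},
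$$\sigma^{\rm ex}(t)=\sum_{|k|\le\Lambda}\int_0^t\widehat h_k(sk)\dd s+O(C_T\hbar^2).$$
Since $h_k$ is even,
$$\int_0^\infty\widehat h_k(sk)\dd s=\pi\int h_k(z)\,\delta_0(k\cdot z)\dd z=q_k^{\rm ex}+O(\hbar^2\tau_k/|k|),$$
where the error comes from $\vartheta$. Also
$$\int_0^\infty\int_t^\infty|\widehat h_k(sk)|\dd s\dd t\le C\tau_k|k|^{-2}\le C|k|^{-4}.$$
We conclude that
\begin{equation}\label{eq:exchange}
\int_0^t\sigma^{\rm ex}(s)\dd s=t\sum_{|k|\le\Lambda}q_k^{\rm ex}+O(1),\qquad|q_k^{\rm ex}|\le C\frac{\tau_k}{|k|}.
\end{equation}
Again the second bound holds for all $k$.

\subsection{Step 6: Conclusion of Theorem \ref{thm:1}}
The bounds in \eqref{eq:direct} and \eqref{eq:exchange} show that the series \eqref{eq:QN} converges absolutely. Its part $|k|>\Lambda$ is $O(\hbar^{-2}\Lambda^{-2})=O(\hbar^3)$. Insert \eqref{eq:direct} and \eqref{eq:exchange} into \eqref{eq:reduced}, and take $\delta$ so small that $C_T\le N^\theta$. This gives \eqref{eq:main}. All restrictions on $\delta$ depended only on $\theta$. \qed

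\section{Proof of Theorem \ref{thm:2}}\label{sec:thm2}

By \eqref{eq:direct} and \eqref{eq:exchange},
$$\sum_k|q_k^{\rm ex}|+\sum_{|k|>1/\hbar}|q_k^{\rm dir}|\le C\hbar^2\sum_k\frac{\jp{\hbar k}^{-4}}{|k|}+C\hbar^{-2}\sum_{|k|>1/\hbar}|k|^{-5}\le C .$$
Now let $|k|\le1/\hbar$. In every Schwartz seminorm,
$$D_kf=k\cdot\nabla f+O(\hbar|k|^2),\quad D_k\phi=k\cdot\nabla\phi+O(\hbar|k|^2),\quad S_k=F+O(\hbar|k|).$$
By Lemma \ref{lem:Volterra}, $|\epsilon_\hbar|^{-2}=1+O(|k|^{-2})$. Therefore
$$q_k^{\rm dir}=-\frac{\pi g^2}{2|k|^3}\Big(U(k/|k|)+O\big(\hbar|k|+|k|^{-2}\big)\Big),$$
where, for a unit vector $e$,
\begin{multline*}
U(e)=\iint\delta_0\big(e\cdot(w-w')\big)\;e\cdot\big(\nabla\phi(w)-\nabla\phi(w')\big)\\
\times e\cdot\big(F(w')\nabla f(w)-F(w)\nabla f(w')\big)\dd w\dd w' .
\end{multline*}
The error terms have a bounded sum over $|k|\le1/\hbar$. The function $U$ is smooth on the sphere, uniformly in $\lambda$. Comparing the sum with an integral, we get
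$$\sum_{0<|k|\le1/\hbar}|k|^{-3}U(k/|k|)=\log(1/\hbar)\int_{S^2}U(e)\dd e+O(1).$$
Finally,
$$\int_{S^2}\delta_0(e\cdot z)\,e\otimes e\dd e=\pi\,\frac{\Pi(z)}{|z|}.$$
Integrating \eqref{eq:Landau} by parts and symmetrizing in $v$ and $v'$, we see that
$$-\frac{\pi g^2}2\int_{S^2}U(e)\dd e=\int\phi\,Q_{\rm L}(f).$$
This proves \eqref{eq:log}. The expansion of $f_N(t)$ follows from \eqref{eq:log} and Theorem \ref{thm:1}. \qed

\end{document}
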